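# Dirac zero modes and a positive mass theorem for nonpositively curved Einstein backgrounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the volume-renormalized mass is nonnegative, in every dimension, relative to any complete Einstein manifold of negative scalar curvature, nonpositive sectional curvature and positive injectivity radius. This includes nonpositively curved Poincaré–Einstein manifolds with arbitrary conformal infinity. We assume that the chart at infinity extends to a map into the background and that the induced covering is spin. As a consequence, a negatively curved Poincaré–Einstein metric on a ball is determined by its conformal infinity. The proof uses a family of Dirac operators whose potentials are centered at the barycenter of their own zero modes.

## 1. Introduction

The positive mass theorem of Schoen–Yau [SY79] and Witten [Wit81] identifies Euclidean space as the ground state among asymptotically Euclidean manifolds of nonnegative scalar curvature. Its hyperbolic counterpart [Wan01, CH03] relies on static potentials, which a general Poincaré–Einstein manifold does not have. The volume-renormalized mass of Dahl, Kröncke and McCormick [DKM23] needs no such potentials and is defined for arbitrary conformal boundary. This raises the question of which Einstein manifolds are its ground states.

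Locally, the answer is governed by stability: a linearly stable and integrable Poincaré–Einstein metric is a local minimizer [DKM23]. Related perturbative results appear in [HJS16, CSY25].

The global results in the literature concern the background $\mathbb H^3$. Positivity on $\mathbb R^3$ was deduced in [DKM23] from work of Brendle and Chodosh [BC14]. Kröncke, Oronzio and Pinoy [KOP25] allowed more general topology, by means of a monotonicity formula for the Green function. They point out that the limit of their monotone quantity is unknown for other conformal boundaries. McCormick [McC26] removed the topological assumptions by transplanting large pieces of the manifold into closed hyperbolic manifolds and applying Perelman's work. A general background cannot be closed up in this way.

In this paper we prove a global theorem for all nonpositively curved backgrounds. By a *background* we mean a connected, complete, noncompact manifold $(X^n,h)$, $n\ge3$, with
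$$\operatorname{Ric}_h=-(n-1)h,\qquad \sec_h\le 0,\qquad \operatorname{inj}(X,h)>0 .$$
A connected complete manifold $(M,g)$ is *asymptotic* to $(X,h)$ if there are compact domains $K\subset M$, $K'\subset X$ and a diffeomorphism $\varphi:\overline{M\setminus K}\to\overline{X\setminus K'}$ such that $k=\varphi_*g-h$ satisfies
$$|k|_2:=|k|+|\nabla k|+|\nabla^2k|\in L^2,\qquad |k|_2\to0\ \text{ at infinity}.$$
For a Poincaré–Einstein background this holds under the usual decay of order $\delta>(n-1)/2$.

Let $X_j$ be an exhaustion of $X$ by compact domains, and let $M_j$ be the corresponding exhaustion of $M$. Put $\mathbb U_h(k)=(\operatorname{div}_hk-d\operatorname{tr}_hk)(\mathbf n)\,dA_h$, where $\mathbf n$ is the outer normal, and
$$m_j=\int_{\partial X_j}\mathbb U_h(k)+2(n-1)\big(\operatorname{Vol}_g(M_j)-\operatorname{Vol}_h(X_j)\big).$$
Following [DKM23], the volume-renormalized mass and the renormalized Einstein–Hilbert action are
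$$m_{VR,h}(g)=\lim_{j\to\infty}m_j,\qquad S_h(g)=\lim_{j\to\infty}\Big(\int_{M_j}\big(\mathrm R_g+n(n-1)\big)\,dV_g-m_j\Big),$$
where $\mathrm R_g$ is the scalar curvature. The action is always finite, so the mass exists in $(-\infty,+\infty]$ whenever $\mathrm R_g\ge-n(n-1)$. Our topological hypothesis is the following.

> **(S)** The chart $\varphi$ extends to a smooth map $f:M\to X$, and the pullback $\widehat M\to M$ of the universal covering of $X$ is a spin manifold.

Our main result is a positive mass theorem.

**Theorem 1.1.** *Let $(M,g)$ be asymptotic to a background $(X,h)$, and assume* (S). *If $\mathrm R_g\ge-n(n-1)$, then*
$$m_{VR,h}(g)\ge0 .$$
*If equality holds, then $g$ is Einstein.*

**Example 1.2.** Backgrounds include all convex cocompact hyperbolic manifolds and their small Einstein deformations, such as the Graham–Lee metrics on the ball [GL91, Lee06]. They also include the Einstein symmetric spaces of noncompact type. If $X$ is simply connected, (S) only says that $M$ is spin. If $M=X$ and $\varphi=\mathrm{id}$, (S) is automatic.

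**Remark 1.3.** The existence of $f$ cannot be dropped. Large Euclidean Schwarzschild–anti-de Sitter metrics have the same conformal infinity as a quotient $\mathbb H^4/\mathbb Z$, and smaller renormalized volume [HP83]. We do not know whether the spin assumption is needed.

Below, a *Poincaré–Einstein* metric is an Einstein metric that is conformally compact of class $C^2$ with smooth conformal infinity. The condition $\pi_1(\overline X,\partial X)=0$ means that $\partial X$ is connected and that $\pi_1(\partial X)\to\pi_1(\overline X)$ is onto.

**Theorem 1.4.** *In the setting of Theorem 1.1, let $n\ge4$, let $h$ be Poincaré–Einstein with $\sec_h<0$, and let $\varphi_*g$ be conformally compact of class $C^2$. If $m_{VR,h}(g)=0$, then $g$ and $h$ are isometric near infinity. If moreover $\pi_1(\overline X,\partial X)=0$, then $(M,g)$ is isometric to $(X,h)$.*

**Corollary 1.5.** *Let $\overline X$ be a compact connected manifold of dimension $n\ge4$ with $\pi_1(\overline X,\partial X)=0$, for instance a ball. Two negatively curved Poincaré–Einstein metrics on $X$ with the same conformal infinity are isometric.*

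Uniqueness without a curvature assumption is known for the round sphere and for conformal classes close to it [Qin03, CGJQ24]. Corollary 1.5 involves no closeness condition.

These results follow from a sharp bound for the action which needs no sign condition. With $\kappa=n-1$, put
$$F(\mathrm R)=\Big(\frac{2\kappa-\mathrm R}{(n+2)\kappa}\Big)_+^{(n+2)/2},\qquad \Phi(\mathrm R)=\mathrm R+n\kappa+2\kappa\big(F(\mathrm R)-1\big).$$
The function $\Phi$ is nonnegative and vanishes to second order at $\mathrm R=-n\kappa$.

**Theorem 1.6.** *If $(M,g)$ is asymptotic to a background $(X,h)$ and* (S) *holds, then*
$$S_h(g)\le\int_M\Phi(\mathrm R_g)\,dV_g .$$

Let us describe the proof. A map $u$ from $\widehat M$ to the universal cover $Y$ of $X$ determines, for each $y\in Y$, a Dirac operator with potential $t\exp_y^{-1}u$. Each of these operators has a zero mode. We choose $u$ so that $u(x)$ is essentially the barycenter of the points $y$, weighted by the densities of their zero modes at $x$.

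For this choice, the terms of order $t$ in the Lichnerowicz formula cancel, and a nonnegative term involving the curvature of $X$ remains. As $t\to\infty$, this term controls the total density of the zero modes, which carries the volume of $X$. At infinity, the error terms that are linear in the displacement of $u$ cancel exactly because $h$ is Einstein.

Several ingredients are classical. The family of operators goes back to Gromov–Lawson [GrL83] and Kasparov [Kas88], and its localization to Witten [Wit82]. The singular value estimate for the Clifford term follows Llarull [Lla98]. Barycenter maps were introduced into volume comparison by Besson, Courtois and Gallot [BCG95]. The completion of squares in Section 4 is a form of the Cramér–Rao inequality, and the limits in Section 5 are Schrödinger bridges [Léo14]. What is new here is the self-consistent choice of $u$, the resulting Bochner inequality, and the cancellation at infinity.

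Section 2 collects preliminary material. In Section 3 we construct $u$, and in Section 4 we prove the Bochner inequality. Section 5 treats the limit $t\to\infty$. Theorems 1.6 and 1.1 are proved in Section 6, and Theorem 1.4 and Corollary 1.5 in Section 7.

## 2. Preliminaries

### 2.1. Notation and conventions

We have $\Delta=\operatorname{tr}\nabla^2$, and $\langle\operatorname{Rm}(a,b)b,a\rangle$ has the sign of the sectional curvature. Moreover:

- $\kappa=n-1$ and $\omega(r)=\min\{r,r^2\}$;
- $Y$ is the universal cover of $X$, $\Gamma$ is its deck group, and $\log_p=\exp_p^{-1}$ on $Y$;
- $f$ also denotes the equivariant lift $\widehat M\to Y$, and $\Gamma$-invariant objects on $\widehat M$ are regarded as objects on $M$;
- linear maps carry the Hilbert–Schmidt inner product, and a *contraction* is a map of operator norm at most one;
- $C,c>0$ depend only on $(M,g)$, $(X,h)$ and $f$, and further dependence is shown by subscripts.

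A background satisfies $-\kappa\le\sec_h\le0$. Being Einstein, it has bounded geometry of all orders.

Near infinity we have
$$\mathrm R_g+n\kappa=\operatorname{div}(\operatorname{div}k-d\operatorname{tr}k)+\kappa\operatorname{tr}k+O(|k|_2^2),\qquad dV_g=\big(1+\tfrac12\operatorname{tr}k+O(|k|^2)\big)dV_h .\tag{2.1}$$
Hence two terms of the sequence defining $S_h(g)$ differ by the integral of a density of size $O(|k|_2^2)$. In particular, $S_h(g)$ is finite and independent of the exhaustion.

### 2.2. The curvature form

For symmetric endomorphisms $\Lambda,\Lambda'$ of a tangent space of $Y$, put
$$\mathcal K(\Lambda,\Lambda')=-\sum_{i,j}\langle\operatorname{Rm}(\Lambda e_i,\Lambda'e_j)e_j,e_i\rangle .$$
This form is nonnegative on pairs of nonnegative endomorphisms.

Let $\Lambda\ge0$ have eigenvalues $\lambda_i$ and eigenvectors $e_i$. Put $k_{ij}=-\sec(e_i,e_j)$ and $k_{ii}=0$. These numbers are nonnegative, and all row and column sums equal $\kappa$. The weighted inequality of arithmetic and geometric means therefore gives
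$$\mathcal K(\Lambda,\Lambda)=\sum_{i,j}k_{ij}\lambda_i\lambda_j\ \ge\ n\kappa(\det\Lambda)^{2/n}.\tag{2.2}$$

For a fixed algebraic curvature tensor on $\mathbb R^n$, a smooth function $\phi$ and $\vartheta\in C_c^\infty$, two integrations by parts give
$$\int\vartheta\,\mathcal K(\nabla^2\phi,\nabla^2\phi)=-\int\mathcal K(\nabla^2\vartheta,\nabla\phi\otimes\nabla\phi).\tag{2.3}$$

### 2.3. Comparison estimates

For $p,q\in Y$, let $H_{p,q}$ be the Hessian of $\frac12d(\cdot,q)^2$ at $p$, so that $\nabla_p\log_pq=-H_{p,q}$. Put
$$G_{p,q}=d_p\log_q:T_pY\to T_qY,\qquad \Theta_{p,q}=H_{p,q}-\tfrac12\big(I+G_{p,q}^*G_{p,q}\big).$$
For $a\in T_pY$, let $J_{p,q}a\in T_qY$ be the final value of the Jacobi field along the geodesic from $p$ to $q$ that has initial value $a$ and vanishing initial derivative. By the Jacobi equation, all derivatives of $\log$ and $J$ grow at most exponentially in $d(p,q)$.

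**Lemma 2.1.** *Let $r=d(p,q)$ and $v=\log_pq$.*

1. *$I\le H_{p,q}\le(1+Cr)I$, the map $G_{p,q}$ is a contraction, and $G_{p,q}v=-\log_qp$.*
2. *$\Theta_{p,q}\ge0$, and $\operatorname{tr}(\Theta_{p,q}\Lambda)=\frac12\mathcal K(\Lambda,v\otimes v)+O(r^3|\Lambda|)$ for $r\le1$.*
3. *$\operatorname{tr}H_{p,q}\ge n+c\,\omega(r)$.*
4. *$\langle J_{p,q}a,\log_qp\rangle=-\langle a,v\rangle$. If $a$ is a vector field, then*
$$|\operatorname{Sym}\nabla_q(J_{p,q}a)|+\big|\nabla_p(J_{p,q}a)-G_{p,q}\big(\nabla a-\operatorname{Rm}(\cdot,a)v\big)\big|\le C(|a|+|\nabla a|)\,r^2e^{Cr}.$$

*Proof.* Part 1 is standard comparison geometry, and it implies $\Theta\ge0$. With $\mathcal R=-\operatorname{Rm}(\cdot,v)v$, we have $H=I+\frac13\mathcal R+O(r^3)$ and $G^*G=I-\frac13\mathcal R+O(r^3)$. This gives part 2.

For part 3, write $\operatorname{tr}H=n+r\theta$. Since $H\ge I$, the Riccati equation gives $\theta'\ge\kappa-2\theta/r-\theta^2$. Also $\theta\sim\kappa r/3$ as $r\to0$. Hence $\theta\ge c\min\{r,1\}$.

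The identity in part 4 holds because the tangential component of the Jacobi field is constant. It suffices to prove the estimate for $r\le1$. Let $\Pi$ be parallel transport from $p$ to $q$. Then $G=\Pi+O(r^2)$ and
$$J_{p,q}a=\Pi\big(a+\tfrac12\operatorname{Rm}(v,a)v+O(r^3)\big).$$
Moving either endpoint in a direction $e$ changes $\Pi$ at the rate $\frac12\Pi\operatorname{Rm}(v,e)+O(r^2)$. It changes $v$ at the rate $e+O(r^2)$ if $q$ moves, and $-e+O(r^2)$ if $p$ moves.

By the first Bianchi identity, the derivative of $J_{p,q}a$ in $q$ is therefore $\Pi\operatorname{Rm}(v,a)e+O(r^2)$, whose leading term is skew in $e$. The derivative in $p$ is $\Pi(\nabla_ea-\operatorname{Rm}(e,a)v)+O(r^2)$. ∎

### 2.4. The Clifford bundle

On $\Lambda^*\mathbb R^n$, put $c(a)=a\wedge-\iota_a$ and $\hat c(b)=b\wedge+\iota_b$. These operators anticommute. The first is skew with square $-|a|^2$, and the second is symmetric with square $|b|^2$.

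Let $W\to\widehat M$ be associated with the spin structure through the action $c$ of $\operatorname{Spin}(n)$. This action commutes with $\hat c$ and preserves parity. So $W$ is a graded Clifford bundle with a parallel action $\hat c$ of $\mathbb R^n$. Its Dirac operator satisfies $D^2=\nabla^*\nabla+\mathrm R_g/4$. We identify each $T_yY$ with $\mathbb R^n$ by a smooth orthonormal frame.

## 3. Existence of self-consistent zero modes

In Sections 3–5 we assume that $k$ has compact support. Then $M$ has bounded geometry, $f$ has bounded derivatives, and $f:\widehat M\to Y$ is proper of degree $\pm1$. We fix the following data:

- a number $t\ge1$ and a compact domain $X'\subset X$;
- a smooth function $\eta:M\to[\eta_0,\eta_1]$, where $0<\eta_0\le1\le\eta_1$, which is constant outside a compact set and satisfies $|\nabla\eta|\le\eta$.

For $L\ge1$, let $\mathscr C_L$ be the set of continuous equivariant maps $u:\widehat M\to Y$ with $d(u,f)\le L$. Via $u\mapsto\log_fu$, this is a closed ball in the Banach space of bounded continuous sections of $f^*TX$. For $u\in\mathscr C_L$ and $y\in Y$, put
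$$Z=\log_yu,\qquad r_y=d(f,y),\qquad D_y=D+t\,\hat c(Z).$$
If $u$ is smooth, then
$$D_y^2=\nabla^*\nabla+\frac{\mathrm R_g}4+t^2|Z|^2+t\sum_ic(e_i)\hat c(\nabla_iZ).\tag{3.1}$$

### 3.1. Zero modes and their decay

**Lemma 3.1.** *The operator $D_y$ is self-adjoint, has compact resolvent, and has nontrivial kernel.*

*Proof.* For $u=f$, formula (3.1) gives $\|D_y\psi\|^2\ge\|\nabla\psi\|^2+\int(t^2r_y^2-Ct)|\psi|^2$, and $r_y$ is proper. Since $\log_y$ is $1$-Lipschitz, any other $u\in\mathscr C_L$ gives a bounded perturbation. This proves the first two claims. It also shows that the graded index is independent of $t$ and of bounded changes of $Z$.

We may thus assume that $Z$ is smooth and proper with nondegenerate zeros. Near a zero, $D_y$ is modelled on Witten's operator $d+d^*+t\hat c(Z)$. As $t\to\infty$, the low modes localize at the zeros, and each zero contributes $\operatorname{sign}\det dZ$ to the index [Wit82; Zha01, Chapter 4]. Properness of $Z$ excludes contributions from infinity. So the index is $\deg Z=\pm1$. ∎

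Choose a relatively compact Borel set $Y_0\subset Y$ that projects bijectively onto $X'$. For $y\in Y_0$, let $\psi_l$ be an orthonormal eigenbasis of $D_y$ with eigenvalues $\lambda_l$. Define the finite family of spinors
$$\Psi_y=(\sqrt{a_l}\,\psi_l)_l,\qquad a_l=\frac{(t^{-1}-\lambda_l^2)_+}{\sum_m(t^{-1}-\lambda_m^2)_+}.$$
Admitting these small eigenvalues makes the construction continuous in $u$. We transport the construction by $\Gamma$ to $y\in\Gamma Y_0$, and put $\Psi_y=0$ for all other $y$.

Define $P(x,y)$ and $\mu(x,y):T_x\widehat M\to T_yY$ by
$$P=|\Psi_y(x)|^2,\qquad\langle\mu a,b\rangle=-\langle c(a)\hat c(b)\Psi_y,\Psi_y\rangle .$$
We write $\mu=P\nu$ with $\nu$ a contraction. These quantities do not depend on the eigenbasis, are Borel in $y$, and are $\Gamma$-invariant. Finally, put
$$\rho(x)=\int_YP(x,y)\,dy,\qquad\bar\rho=\max\{1,\sup\rho\}.$$
Since $\int_{\widehat M}P(\cdot,y)=1$ for $y\in\Gamma Y_0$, every $\chi\ge0$ on $X$ satisfies
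$$\int_M\int_Y\chi(y)P\,dy=\int_{X'}\chi .\tag{3.2}$$

For a $T_yY$-valued function $b$ on $\widehat M$, direct differentiation gives $\operatorname{div}(\mu^*b)=\langle\mu,\nabla b\rangle+2\langle D\Psi_y,\hat c(b)\Psi_y\rangle$. Hence
$$\operatorname{div}(\mu^*b)=\langle\mu,\nabla b\rangle-2t\langle Z,b\rangle P+O(t^{-1/2}|b|P).\tag{3.3}$$

**Lemma 3.2.** *There is $a>0$, independent of $L$, $u$ and $y$, such that*
$$P(x,y)\le C_t\,(L+r_y)^n\,e^{-a(r_y-L)_+^2}.$$
*The local Hölder norms of $\Psi_y$ satisfy a bound of the same form.*

*Proof.* Put $s=(r_y-L)_+$. On $\{s>0\}$, the unit vector $b=r_y^{-1}\log_yf$ satisfies $|\nabla b|\le C$ and $\langle Z,b\rangle\ge s$. So (3.3) gives $\operatorname{div}(\mu^*b)\le(C-2s)P$ there.

Multiply by $\beta=e^{a\min\{s,m\}^2}-1$, where $a$ is so small that $|\nabla\beta|\le s(\beta+1)$, and integrate by parts. This gives
$$\int\big((s-C)\beta-s\big)P\le0 .$$
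For a fixed large $s_0$ and $m\ge s_0$, the bracket is at least $\beta$ on $\{s\ge s_0\}$ and is bounded elsewhere. Letting $m\to\infty$, we obtain $\int e^{as^2}P\le C$.

Finally, $|D\Psi_y|\le(1+t(L+r_y))|\Psi_y|$. Interior estimates on balls of radius comparable to $(t(L+r_y))^{-1}$ give the claim, after decreasing $a$. ∎

### 3.2. The fixed point

**Theorem 3.3.** *There is a smooth equivariant map $u$, at bounded distance from $f$, such that*
$$t\int_Y\log_uy\ P\,dy+\bar\rho\,\eta\,\log_uf=0 .\tag{3.4}$$

*Proof.* For $u\in\mathscr C_L$, put $\epsilon=\bar\rho\eta/t$. Let $\mathcal Tu(x)$ be the barycenter of the measure $P(x,y)\,dy+\epsilon\delta_{f(x)}$. The fixed points of $\mathcal T$ are the solutions of (3.4).

Put $\epsilon_0=\eta_0/t$. Convexity of the distance function gives
$$d(\mathcal Tu,f)\le\frac1{\rho+\epsilon}\int r_yP\,dy\le\frac{1+\epsilon_0/2}{1+\epsilon_0}\,L+\frac1{\epsilon_0}\int_{\{r_y>(1+\epsilon_0/2)L\}}r_yP\,dy .$$
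Volume growth in $Y$ is at most exponential. By Lemma 3.2, the last integral therefore tends to zero uniformly as $L\to\infty$. So $\mathcal T$ maps $\mathscr C_L$ to itself for large $L$.

Fix such an $L$. The function minimized by the barycenter is uniformly convex. By Lemma 3.2, the maps $\mathcal Tu$ are then uniformly Hölder continuous. Since $X'$ is compact, $d(\mathcal Tu,f)$ tends to zero at infinity in $M$, uniformly in $u$. Thus $\mathcal T(\mathscr C_L)$ is relatively compact.

Uniform convergence of $u$ implies norm resolvent convergence of $D_y$, and hence convergence of $P(\cdot,y)$ in $L^1$. By Lemma 3.2 and dominated convergence, $\mathcal T$ is continuous. Schauder's theorem gives a fixed point.

If the fixed point is of class $C^{j,\alpha}$, then $\Psi_y$ is of class $C^{j+1,\alpha}$. Its norms still have Gaussian decay in $r_y$, because the derivatives of $\log$ grow at most exponentially. The implicit function theorem applied to (3.4) then shows that $u$ is of class $C^{j+1,\alpha}$. Hence $u$ is smooth. ∎

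The Gaussian decay justifies all differentiations under the integral sign and all integrations by parts below.

## 4. A Bochner inequality for the zero modes

From now on, $u$ is the map given by Theorem 3.3. Choose a measurable polar decomposition $du=\Lambda U$, where $U:T_x\widehat M\to T_uY$ is an isometry and $\Lambda\ge0$. We will never differentiate $U$. Put
$$\sigma=\operatorname{tr}\Lambda,\qquad z=\log_uy,\qquad w=\log_uf,\qquad r=d(u,f),$$
$$E_i=\nabla_i\Psi_y-t\langle Ue_i,z\rangle\Psi_y,\qquad\mathcal C=t\int z\otimes z\,P\,dy,\qquad\tau=\operatorname{tr}\mathcal C .$$
The definition of $E$ implies
$$\nabla_iP=2t\langle Ue_i,z\rangle P+2\langle E_i,\Psi_y\rangle,\qquad\nabla_i\mu=2t\langle Ue_i,z\rangle\mu+O(|E|\sqrt P).\tag{4.1}$$

We consider three nonnegative functions on $M$,
$$\mathcal E=\int|E|^2dy,\qquad\mathcal D=\frac t2\int\big|(G_{u,y}-\nu U^*)\Lambda^{1/2}\big|^2P\,dy,\qquad\mathcal G=t\int\operatorname{tr}(\Theta_{u,y}\Lambda)P\,dy,$$
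together with
$$\mathcal F=-\langle U,\nabla(\eta w)\rangle=\eta\big(\operatorname{tr}(H_{u,f}\Lambda)-\langle G_{f,u}df,U\rangle\big)-\langle U\nabla\eta,w\rangle .\tag{4.2}$$

**Theorem 4.1.** *On $M$ we have*
$$\frac12\Delta\rho\ \ge\ \Big(\frac{\mathrm R_g}4-\frac1t\Big)\rho+\mathcal E+\mathcal D+\mathcal G+\bar\rho\,\mathcal F .$$

*Proof.* We have $|Z|=|z|$ and $\nabla Z=G_{u,y}\Lambda U$. Since $\lambda_l^2\le1/t$ whenever $a_l>0$, formula (3.1) gives
$$\frac12\Delta P\ge|\nabla\Psi_y|^2+t^2|z|^2P-t\langle G_{u,y}\Lambda U,\nu\rangle P+\Big(\frac{\mathrm R_g}4-\frac1t\Big)P .\tag{4.3}$$
Completing the square,
$$|\nabla\Psi_y|^2+t^2|z|^2P=|E|^2+t\langle U\nabla P,z\rangle .$$

Differentiating (3.4) in the direction $e_i$ yields
$$t\int z\,\nabla_iP\,dy=t\int H_{u,y}\Lambda Ue_i\,P\,dy-\bar\rho\,\nabla_i(\eta w).\tag{4.4}$$
Pairing with $Ue_i$ and summing over $i$, we find
$$t\int\langle U\nabla P,z\rangle\,dy=t\int\operatorname{tr}(H_{u,y}\Lambda)P\,dy+\bar\rho\,\mathcal F .$$

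Finally, since $\nu$ is a contraction,
$$\operatorname{tr}(H\Lambda)-\langle G\Lambda U,\nu\rangle\ge\operatorname{tr}(\Theta\Lambda)+\tfrac12\big|(G-\nu U^*)\Lambda^{1/2}\big|^2 .$$
Integrating (4.3) in $y$ completes the proof. ∎

By (3.4) and (4.1), we also have
$$\bar\rho\,\eta\,r=\Big|t\int zP\,dy\Big|\le\tfrac12|\nabla\rho|+\sqrt{\rho\,\mathcal E}.\tag{4.5}$$

**Corollary 4.2.** *For every unit ball $B\subset M$,*
$$\int_B|\nabla\rho|^2\le C_{\eta_1}\bar\rho^2,\qquad\int_B\big(\mathcal E+\mathcal D+\mathcal G+\bar\rho\eta(\sigma+r)\big)\le C_{\eta_1}\bar\rho,\qquad\int_B\tau\le C_{\eta_1}\bar\rho/\eta_0 .$$
*If $\bar\rho>1$, then $\int_B\rho\ge\bar\rho/C_{\eta_1}$ for some unit ball $B$. In particular, $\bar\rho\le1+C_{\eta_1}\operatorname{Vol}(X')$.*

*Proof.* By (4.2), $\mathcal F\ge\eta(\sigma-C-r)$. Together with Theorem 4.1 and (4.5), this gives
$$\tfrac12\Delta\rho+\tfrac12|\nabla\rho|+C_{\eta_1}\bar\rho\ \ge\ \tfrac12\mathcal E+\mathcal D+\mathcal G+\bar\rho\eta\sigma .$$
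Testing against $\vartheta^2\rho$, for a cutoff $\vartheta$, gives the first bound. Testing against $\vartheta$ and using (4.5) gives the second. The third follows from the second and the inequality $\frac12\Delta\rho\ge t\tau-t\rho\sigma-C\rho$, which is a consequence of (4.3).

The local maximum principle gives
$$\rho(x)\le Cs^{-n}\int_{B_s(x)}\rho+C_{\eta_1}s^2\bar\rho$$
for small $s$. Choose $s$ so that the last term is at most $\bar\rho/2$. This yields the required ball, and (3.2) then bounds $\bar\rho$. ∎

Insert (4.1) into (4.4), and use $|H_{p,q}-I|\le C\,d(p,q)$ and $\bar\rho\eta r\le\sqrt{t\rho\tau}$. This gives
$$|2\mathcal C-\rho\Lambda|\le C_{\eta_1,X'}\,t^{-1/2}\big(1+\sigma+\sqrt{\mathcal E}\big)\big(1+\sqrt\tau\big).\tag{4.6}$$

## 5. A semiclassical estimate for the curvature term

In this section $\eta$ and $X'$ are fixed, and $o(1)$ refers to $t\to\infty$. A *weight* is a positive integrable Lipschitz function $\chi$ on $M$ such that $|\nabla\log\chi|$ is bounded. The bounds of Corollary 4.2 can be summed against any weight. Put
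$$\mathcal M=\int|\nu-G_{u,y}U|^2P\,dy\le4n\rho .$$

**Proposition 5.1.** *Uniformly over weights with a fixed bound on $|\nabla\log\chi|$,*
$$\int\chi\,\mathcal G\ge\frac{n\kappa}4\int\chi\,\rho^{1+2/n}-o(1)\int\chi,\qquad\int\chi\,\mathcal M=o(1)\int\chi .$$

We first treat the Euclidean model that arises after rescaling. Here and below, $\operatorname{av}_B$ denotes the mean value over $B$.

**Lemma 5.2.** *Given $N\ge1$ and $\theta>0$, there is $T>0$ with the following property. Let $\mathcal K$ come from an algebraic curvature tensor on $\mathbb R^n$ with $\sec\le0$ and $\operatorname{Ric}=-\kappa$. Let $\rho_0\in[1/N,N]$, let $\phi$ be smooth and convex on $B_T$, and let $P\ge0$ be a function on $B_T\times\mathbb R^n$. Assume that*
$$\int P\,dy=\rho_0,\qquad\int_{B_T}P\,dx\le1,\qquad\int|y-\nabla\phi|^2P\,dy=\frac{\rho_0}2\Delta\phi,\qquad\operatorname{av}_{B_T}\Delta\phi\le2N^2 .$$
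*Then $\operatorname{av}_{B_T}\mathcal K(\nabla^2\phi,\nabla^2\phi)\ge n\kappa\rho_0^{2/n}-\theta$.*

*Proof.* Suppose there are counterexamples with $T\to\infty$. After passing to a subsequence, $\mathcal K$ and $\rho_0$ converge. The convex functions $T^{-2}\phi(Tx)$ have Hessians bounded in $L^1(B_1)$. After subtracting affine functions, a subsequence converges locally uniformly to a convex function $\phi_\infty$, and the gradients converge in $L^2_{\rm loc}$.

Rescale $y$ by $1/T$ and translate it accordingly. The measures $P\,dx\,dy$, suitably normalized, then have first marginal $\rho_0\,dx$ and second marginal at most $dy$. Their mean square distance from the graph of the gradient is $O(T^{-2})$. Hence
$$(\nabla\phi_\infty)_*(\rho_0\,dx)\le dy .$$
Apply this to small balls around a point where $\phi_\infty$ is twice differentiable. It follows that the Alexandrov Hessian satisfies $\det D^2\phi_\infty\ge\rho_0$ almost everywhere.

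Let $\vartheta\in C_c^\infty(B_1)$ with $0\le\vartheta\le1$. By (2.3), the integrals $\int\vartheta\,\mathcal K(\nabla^2\cdot,\nabla^2\cdot)$ have the same limit along our sequence as along the mollifications of $\phi_\infty$. The Hessians of these mollifications converge to $D^2\phi_\infty$ almost everywhere. By Fatou's lemma and (2.2), the limit is at least $n\kappa\rho_0^{2/n}\int\vartheta$. Letting $\vartheta\uparrow1$ gives a contradiction. ∎

*Proof of Proposition 5.1.* Fix $\theta>0$ and a number $N$ larger than the bound for $\bar\rho$ in Corollary 4.2. Let $T$ be given by Lemma 5.2, and put $\mathcal B_x=B(x,T/\sqrt t)$. Call $x$ *good* if
$$\operatorname{av}_{\mathcal B_x}(\sigma+\tau)\le N,\qquad\operatorname{av}_{\mathcal B_x}(\mathcal E+\mathcal D+|\nabla\rho|^2)\le\sqrt t,\qquad\operatorname{av}_{\mathcal B_x}\rho\ge1/N .\tag{5.1}$$

**Step 1:** *It suffices to show that every sequence of good points $x_j$, with $t=t_j\to\infty$, has a subsequence along which*
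$$\operatorname{av}_{\mathcal B_{x_j}}\mathcal M\to0,\qquad\liminf\ \operatorname{av}_{\mathcal B_{x_j}}\Big(\mathcal G-\frac{n\kappa}4\rho^{1+2/n}+\theta\rho\Big)\ge0 .\tag{5.2}$$

Indeed, (5.2) then holds uniformly at all good points. By Corollary 4.2, the set where one of the first two conditions in (5.1) fails has $\chi$-measure $O(1/N+t^{-1/2})\int\chi$. Where the third condition fails, the averages of $\mathcal M$ and $\rho^{1+2/n}$ are $O(1/N)$. The implied constants do not depend on $N$ or $\theta$.

Moreover, $\int\chi(x)\operatorname{av}_{\mathcal B_x}\psi\,dx=(1+o(1))\int\chi\psi$ for every $\psi\ge0$. We integrate over $x$, let $t\to\infty$, and then let $N\to\infty$ and $\theta\to0$.

**Step 2:** *After rescaling, the densities converge to a function $P_\infty$ with nondegenerate covariance.*

Lift $\mathcal B_{x_j}$ to $\widehat M$, and identify it with $B=B_T$ by normal coordinates for $tg$. Let $p_j$ be the barycenter of $u$ over this ball. Identify $Y$ with $\mathbb R^n$ by normal coordinates for $th$ at $p_j$. On both sides we use radially parallel frames. We pass to subsequences freely, and assume that the curvature tensors at $p_j$ converge.

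In these coordinates, $u$ becomes a map $v_j$ that is bounded in $W^{1,1}(B)$. So $v_j\to v$ in $L^1$ and almost everywhere.

Let $P_j$ and $\mu_j$ be the Lebesgue densities of the measures $P\,dy$ and $\mu\,dy$, and put $z_j=\sqrt t\,z$. Then
$$\int P_j\,dy=\rho,\qquad\int|z_j|^2P_j\,dy=\tau,\qquad|y-v_j|\le|z_j|,\qquad\int_BP_j\,dx\le1+o(1),$$
where the last bound is locally uniform in $y$. When $y$ and $v_j$ stay bounded, we have $z_j=y-v_j+o(1)$ and $G_{u,y}=I+o(1)$. By (4.1) and (5.1),
$$\partial_iP_j=2\langle Ue_i,z_j\rangle P_j+o(1),\qquad\partial_i\mu_j=2\langle Ue_i,z_j\rangle\mu_j+o(1)\qquad\text{in }L^1(B\times\mathbb R^n).\tag{5.3}$$

In particular, the $x$-derivatives of $P_j$ and $\mu_j$ are bounded in $L^1$. For bounded $y$, the inequalities of Hölder and Sobolev give
$$\int_BP_j^{1+1/n}dx\le\|P_j\|_{L^{n/(n-1)}(B)}\|P_j\|_{L^1(B)}^{1/n}\le C_T\|P_j(\cdot,y)\|_{W^{1,1}(B)} .$$
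So $P_j$ and $\mu_j$ converge weakly in $L^{1+1/n}_{\rm loc}$ to functions $P_\infty$ and $\mu_\infty$, and $\int_BP_\infty\,dx\le1$. Their integrals against a fixed $\vartheta(y)\in C_c$ are bounded in $W^{1,1}(B)$. We may therefore assume that, for almost every $x$, the measures $P_j(x,y)\,dy$ and $\mu_j(x,y)\,dy$ converge vaguely to $P_\infty(x,y)\,dy$ and $\mu_\infty(x,y)\,dy$.

By (5.1), $\rho$ converges almost everywhere to a constant $\rho_0\in[1/N,N]$. By (4.5) and (5.1), $\int z_jP_j\,dy\to0$ almost everywhere. Fatou's lemma gives $\liminf\tau<\infty$ almost everywhere, which provides tightness. Hence
$$\int P_\infty\,dy=\rho_0,\qquad\int(y-v)P_\infty\,dy=0 .\tag{5.4}$$
The covariance $\mathcal C_\infty=\int(y-v)\otimes(y-v)P_\infty\,dy$ satisfies $\operatorname{av}_B\operatorname{tr}\mathcal C_\infty\le N$. It is positive definite almost everywhere, because $P_\infty(x,\cdot)$ is a function of positive mass.

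**Step 3:** *We have $\operatorname{av}\mathcal M\to0$, and $U$ converges to a constant orthogonal matrix.*

By (5.1), the right-hand side of (4.6) tends to zero in measure. Lower semicontinuity of second moments then gives, for almost every $x$,
$$\Lambda\ge2\mathcal C_\infty/\rho_0-o(1).\tag{5.5}$$
Also $\mathcal D/t\to0$ almost everywhere, and $\mathcal D/t\ge\frac12\lambda_{\min}(\Lambda)\mathcal M$. Thus $\mathcal M\to0$ almost everywhere and, being bounded, in $L^1$.

It follows that every limit point $U_\infty(x)$ of $U(x)$ satisfies $\mu_\infty(x,\cdot)=P_\infty(x,\cdot)U_\infty(x)$. This determines $U_\infty(x)$, so $U\to U_\infty$ almost everywhere.

We can now pass to the limit in (5.3), tested against $\vartheta(y)\in C_c$. Uniform integrability in $x$ follows from $\int|z_j|P_j\,dy\le\sqrt{\rho\tau}$. We obtain
$$\partial_iP_\infty=2\langle U_\infty e_i,y-v\rangle P_\infty,\qquad\partial_i(P_\infty U_\infty)=2\langle U_\infty e_i,y-v\rangle P_\infty U_\infty .$$
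Integrating the second equation in $y$ and using (5.4) gives $\partial_iU_\infty=0$. After an orthogonal change of the $x$-coordinates, $U_\infty=I$.

**Step 4:** *The limit satisfies the hypotheses of Lemma 5.2.*

For almost every $y$, the function $\psi=e^{-2x\cdot y}P_\infty(\cdot,y)$ lies in $W^{1,1}(B)$ and solves $\nabla\psi=-2v\psi$. Suppose $\psi\not\equiv0$. Since $|\nabla\log(\psi+s)|\le2|v|$, the Poincaré inequality shows, as $s\downarrow0$, that $\log\psi\in W^{1,1}$ with gradient $-2v$. Consequently,
$$P_\infty=e^{2x\cdot y-2\phi(x)}q(y),\qquad\nabla\phi=v,$$
for some functions $\phi$ and $q\ge0$.

By (5.4), $\rho_0e^{2\phi}=\int e^{2x\cdot y}q(y)\,dy$. So $\phi$ is smooth and convex in $B$, and $\nabla^2\phi=2\mathcal C_\infty/\rho_0$. The remaining hypotheses were verified in Step 2.

**Step 5:** *The second assertion in (5.2) holds.*

Since $\Theta\ge0$, we can bound $\mathcal G$ from below by cutting off in $y$ and replacing $\Lambda$ by any smaller nonnegative matrix. By (5.5) and Lemma 2.1(2), for almost every $x$,
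$$\liminf\mathcal G\ge\tfrac12\mathcal K(\nabla^2\phi,\mathcal C_\infty)=\tfrac{\rho_0}4\mathcal K(\nabla^2\phi,\nabla^2\phi).$$
Fatou's lemma and Lemma 5.2 give (5.2). ∎

**Corollary 5.3.** *For large $t$ we have $\bar\rho\le C_{\eta_1}$, with a constant independent of $\eta_0$ and $X'$.*

*Proof.* Assume that $\bar\rho>1$, and let $x$ be the center of the ball given by Corollary 4.2. Apply Proposition 5.1 to $\chi=e^{-Ad(\cdot,x)}$, with $A$ fixed and large. This gives
$$\bar\rho^{1+2/n}\le C_{\eta_1}\int\chi\,\mathcal G+o(1)\le C_{\eta_1}\bar\rho+o(1).\qquad∎$$

## 6. A positive mass theorem in all dimensions

We first prove Theorem 1.6 for compactly supported $k$, and then pass to the general case by approximation. For such $k$ and large $j$, the inequality of Theorem 1.6 takes the following form.

**Theorem 6.1.** *If $k$ has compact support and* (S) *holds, then*
$$\mathcal I:=\int_M\big(F(\mathrm R_g)-1\big)\,dV_g+\operatorname{Vol}_g(M_j)-\operatorname{Vol}_h(X_j)\ge0 .$$

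*Proof.* By bounded geometry, there is a smooth function $\ell$ on $X$ that is comparable at infinity to the distance from a point and satisfies $|\nabla\ell|\le1$ and $|\nabla^2\ell|\le C$. We may assume that $\ell<0$ on $K'\cup f(K)\cup\operatorname{supp}k$. We pull $\ell$ back to $Y$ and to $M$.

Over $\{\ell>0\}$, the map $f$ is an isometry, and we use it to identify tangent spaces. There we put
$$V=\log_fu,\qquad\mathcal U=n-\langle U,G_{f,u}\rangle\ge\tfrac12|U-G_{f,u}|^2 .$$

**Step 1:** *There are $c_0,c_1\in(0,1)$ with $c_0\le c_1/2$ such that, if $|\nabla\eta|\le c_0\eta$, then on $\{\ell>0\}$*
$$\mathcal F-\operatorname{div}(\eta V)\ge c_1\eta\,(\omega(r)+\mathcal U).\tag{6.1}$$

We have $\operatorname{div}V=\operatorname{tr}(G_{u,f}du)-\operatorname{tr}H_{f,u}\le\sigma-\operatorname{tr}H_{f,u}$ and $w=-G_{f,u}V$. By (4.2) and Lemma 2.1,
$$\mathcal F-\operatorname{div}(\eta V)\ge\eta\big(c\,\omega(r)+\mathcal U\big)-|\nabla\eta|\,|(G_{f,u}-U)V| .$$
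The last factor is at most $r\min\{\sqrt{2\mathcal U},2\}\le2(\omega(r)+\mathcal U)$. This proves (6.1) for small $c_0$.

We now choose three cutoffs, depending on parameters $\eta_1$, $\xi_0$, $\eta_0$, $\ell_*$ to be fixed at the end.

- For small $\xi_0>0$, let $\xi=\min\{1,\ \xi_0\min\{\ell_+,1\}e^{c_0\ell}\}$. Then $|\nabla\xi|\le c_0\xi$ on $\{\ell>1\}$, and $|\nabla\xi|\le C\xi_0$ on $\{\ell<1\}$.
- Let $\eta$ be a function of $\ell$ that equals $\eta_0$ on $\{\xi<1\}$, equals $\eta_1>\eta_0$ outside a compact set, and satisfies $|\nabla\eta|\le c_0\eta$.
- Fix $A$ with $\int_Xe^{-A\ell}<\infty$, and take $\ell_*$ so large that $\eta=\eta_1$ on $\{\ell\ge\ell_*\}$. Put $\zeta=e^{-A|\ell-\ell_*|}$ and $\chi=e^{-A\psi(\ell-\ell_*)}$. Here $\psi$ is a fixed smooth function with $0\le\psi'\le1$, $\psi(s)=0$ for $s\le0$, and $\psi(s)=s-1$ for $s\ge2$.

Both $\zeta$ and $\chi$ are weights, and
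$$\zeta\le\chi,\qquad|\nabla\chi|+|\nabla^2\chi|\le C\zeta,\qquad\int_M\chi F(\mathrm R_g)-\int_X\chi=\mathcal I .\tag{6.2}$$
We write $\mathcal O=\{\eta=\eta_1\}$. As before, $o(1)$ refers to $t\to\infty$ with all other parameters fixed.

**Step 2:** *With $\mathcal B=-\int\big(\frac12\rho\Delta\chi+\bar\rho\eta\langle\nabla\chi,V\rangle\big)$, we have*
$$\frac\kappa2\int\chi\big(\rho-F(\mathrm R_g)\big)+\mathcal B+\frac{c_1}2\bar\rho\,\eta_1\int_{\mathcal O}\chi(\omega(r)+\mathcal U)\le\bar\rho\big(C_{\eta_1}\xi_0+C\eta_0\operatorname{Vol}\{\xi<1\}\big)+o(1).\tag{6.3}$$

Multiply the inequality of Theorem 4.1 by $\chi$ and integrate. We apply Proposition 5.1, together with the elementary inequality
$$\mathrm R\rho+n\kappa\rho^{1+2/n}\ge2\kappa\big(\rho-F(\mathrm R)\big),$$
which follows by minimizing over $\rho\ge0$.

It remains to estimate
$$\int\chi\mathcal F=\int(1-\xi)\mathcal F+\int\chi\xi\big(\mathcal F-\operatorname{div}(\eta V)\big)-\int\eta_0\langle\nabla\xi,V\rangle-\int\eta\langle\nabla\chi,V\rangle .$$
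On $\{\xi<1\}$ we have $\mathcal F\ge-C\eta_0$, which bounds the first term. The second term is bounded from below by (6.1), and the last term belongs to $\mathcal B$.

In the third term, the region $\{\ell<1\}$ contributes at most $C_{\eta_1}\xi_0$, by the bound for $\eta r$ in Corollary 4.2. Elsewhere, $|\nabla\xi|\,r\le c_0\xi(\omega(r)+1)$. The part containing $\omega(r)$ is absorbed by half of (6.1). The rest is supported in $\{\xi<1\}$. This proves (6.3).

For the next two steps, fix $\alpha$ larger than $A$ and than the exponential rates in Section 2.3. Put
$$\Omega(s)=\cosh(\alpha s)-1,\qquad\beta(s)=\int_0^s\!\!\int_0^{s'}\Omega .$$
Let $\gamma:[0,1]\to Y$ be the geodesic from $u(x)$ to $y$, and let $\varrho(s)=d(f(x),\gamma(s))$. Define
$$\mathcal W=\int\Omega(r_y)P\,dy,\qquad\mathcal N=t\int\!\!\int_0^1\frac{d^2}{ds^2}\beta(\varrho)\,ds\,P\,dy .$$
Hessian comparison and $\beta''(\varrho)\ge\beta'(\varrho)/\varrho$ give
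$$\frac{d^2}{ds^2}\beta(\varrho)\ge\max\Big\{\Omega(\varrho)\dot\varrho^2,\ \frac{\beta'(\varrho)}{\varrho}|z|^2\Big\}.\tag{6.4}$$

Let $b(x,y)\in T_yY$ be equivariant and of at most exponential growth. Along $\gamma$ we have
$$-\langle Z,b(x,y)\rangle=\langle z,b(x,u)\rangle+\int_0^1\langle\nabla_{\dot\gamma}b,\dot\gamma\rangle\,ds .$$
Integrating (3.3) and using (3.4), we obtain
$$\frac12\iint\langle\mu,\nabla_xb\rangle=\int\bar\rho\eta\langle w,b(x,u)\rangle-t\iint\!\!\int_0^1\langle\nabla_{\dot\gamma}b,\dot\gamma\rangle\,ds\,P+O\Big(t^{-1/2}\iint|b|P\Big).\tag{6.5}$$
Double integrals are taken over $x\in M$ and $y\in Y$.

**Step 3:** *The linear terms at infinity cancel:*
$$\frac\kappa2\int\chi\rho+\mathcal B\ge\frac\kappa2\int_{X'}\chi-C\int\zeta\big(\mathcal N+\mathcal W+\bar\rho\,\Omega(r)\big)-C\bar\rho\int_{\mathcal O}\zeta\,\mathcal U-o(1).\tag{6.6}$$

Apply (6.5) to $b=J_{f(x),y}\nabla\chi$, which vanishes for $x\notin\mathcal O$. By Lemma 2.1(4), we have $\langle w,b(x,u)\rangle=-\langle\nabla\chi,V\rangle$. By the same lemma and (6.4), the triple integral in (6.5), with its factor $t$, is $O(\int\zeta\mathcal N)$.

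Put $V_y=\log_{f(x)}y$ and $Q=G_{f,y}^*\nu$. Since $Q$ is a contraction,
$$|\operatorname{Sym}(I-Q)|\le n-\operatorname{tr}Q,\qquad|I-Q|^2\le2(n-\operatorname{tr}Q).$$
The Hessian of $\chi$ is symmetric, and the trace of $-\operatorname{Rm}(\cdot,\nabla\chi)V_y$ equals $\kappa\langle\nabla\chi,V_y\rangle$. So Lemma 2.1(4) gives
$$\langle\nu,\nabla_xb\rangle=\Delta\chi+\kappa\langle\nabla\chi,V_y\rangle+O\big(\zeta\,(\Omega(r_y)+n-\operatorname{tr}Q)\big).$$

Furthermore,
$$n-\operatorname{tr}Q\le\mathcal U+C\big(\Omega(r)+|z|+|\nu-G_{u,y}U|\big).$$
This is trivial if $r\ge1$ or $|z|\ge1$. Otherwise it follows from $G_{u,y}^*G_{f,y}=G_{f,u}+O(|z|)$. After integration against $\zeta P$, the last two terms are $o(1)$, by Corollary 4.2 and Proposition 5.1.

Up to the errors allowed in (6.6), we conclude that
$$\frac\kappa2\int\chi\rho+\mathcal B=\frac\kappa2\iint\big(\chi(f(x))+\langle\nabla\chi,V_y\rangle\big)P .$$
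By Taylor's formula and (6.2), the bracket equals $\chi(y)+O(\zeta(x)\Omega(r_y))$. Now (3.2) gives (6.6).

**Step 4:** *The remaining errors satisfy*
$$\int\zeta\big(\mathcal N+\mathcal W+\bar\rho\,\Omega(r)\big)\le C\bar\rho\int_{\mathcal O}\zeta\,\omega(r)+C_{\eta_0}\bar\rho\int_{M\setminus\mathcal O}\zeta+o(1).\tag{6.7}$$

Apply (6.5) to $b=\zeta(x)\nabla_y\beta(r_y)$. Here $\langle w,b(x,u)\rangle=-\zeta r\beta'(r)$ and $|b|+|\nabla_xb|\le C\zeta\,\Omega(r_y)$. Hence
$$\int\zeta\big(\bar\rho\,\eta\,r\beta'(r)+\mathcal N\big)\le C\int\zeta\,\mathcal W .$$

The square of the derivative of $\sqrt\Omega$ is $\frac{\alpha^2}4(2+\Omega)$. Integrating along $\gamma$ and using (6.4), we find
$$\mathcal W\le2\rho\,\Omega(r)+\alpha^2(\tau+\mathcal N)/t .$$
For large $t$, these two inequalities give
$$\int\zeta\big(\bar\rho\,\eta\,r\beta'(r)+\mathcal N+\mathcal W+\bar\rho\,\Omega(r)\big)\le C_1\bar\rho\int\zeta\,\Omega(r)+o(1),$$
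with $C_1$ independent of the parameters.

Since $r\beta'(r)/\Omega(r)\to\infty$ as $r\to\infty$, the quantity $C_1\Omega(r)-\eta r\beta'(r)$ is at most $C\omega(r)$ where $\eta\ge1$. It is at most $C_{\eta_0}$ everywhere. This proves (6.7).

**Step 5:** *We have $\mathcal I\ge0$.*

Combine (6.3), (6.6) and (6.7). The constants $C$ multiplying the integrals over $\mathcal O$ do not depend on the parameters. Since $\zeta\le\chi$, we can fix $\eta_1$ so large that these integrals are absorbed by the left-hand side of (6.3). Letting $t\to\infty$ and using Corollary 5.3, we obtain
$$\int_{X'}\chi-\int_M\chi F(\mathrm R_g)\le C_{\eta_1}\Big(\xi_0+\eta_0\operatorname{Vol}\{\xi<1\}+C_{\eta_0}\int_{M\setminus\mathcal O}\zeta\Big).$$

As $X'$ exhausts $X$, the left-hand side tends to $-\mathcal I$, by (6.2). The set $M\setminus\mathcal O$ is relatively compact and independent of $\ell_*$, so the last integral tends to zero as $\ell_*\to\infty$. Finally, we let $\eta_0\to0$ and then $\xi_0\to0$. ∎

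*Proof of Theorem 1.6.* Let $\vartheta$ be a cutoff equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Let $g_j$ be obtained from $g$ by replacing $k$ with $\vartheta(\ell-j)k$. Theorem 6.1 says that
$$S_h(g_j)\le\int\Phi(\mathrm R_{g_j})\,dV_{g_j}.$$
By (2.1) and the quadratic vanishing of $\Phi$, both sides differ from their values at $g$ by $O\big(\int_{\{\ell\ge j\}}|k|_2^2\big)$. This tends to zero. ∎

*Proof of Theorem 1.1.* If $\mathrm R_g\ge-n\kappa$, then $F(\mathrm R_g)\le1$. Theorem 1.6 gives
$$m_{VR,h}(g)=\int(\mathrm R_g+n\kappa)\,dV_g-S_h(g)\ge2\kappa\int\big(1-F(\mathrm R_g)\big)dV_g\ge0 .$$

If the mass vanishes, then $\mathrm R_g=-n\kappa$ and $S_h(g)=0$. For every compactly supported symmetric tensor $q$, Theorem 1.6 gives $S_h(g+sq)\le O(s^2)$. So the first variation of the action, which is $-\int\langle\operatorname{Ric}_g+\kappa g,q\rangle$, vanishes. Hence $g$ is Einstein. ∎

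## 7. Rigidity and uniqueness

We use three known facts about Poincaré–Einstein metrics in dimension $n\ge4$. Fix a smooth representative $\gamma$ of the conformal infinity.

**(a) Expansion** [CDLS05, FG12]. In geodesic collar coordinates, such a metric has the form $x^{-2}(dx^2+\gamma_x)$, with $\gamma_0=\gamma$ and $\gamma_x$ polyhomogeneous. For two metrics with the same $\gamma$, the families $\gamma_x$ differ by $x^{n-1}\Xi+O(x^{n-1/2})$. The tensor $\Xi$ is smooth and trace-free, and the expansion can be differentiated. We call the resulting identification of the two collars the *geodesic chart*.

**(b) Unique continuation** [Biq08]. If $\Xi=0$, the two metrics are isometric near infinity, by a map that is the identity on the boundary.

**(c) Deformation** [Biq00; Lee06, Theorem A and its proof]. Let $\sec_h\le0$, and let $\theta$ be a smooth symmetric tensor on $\partial X$. The implicit function theorem gives Einstein metrics $h_s$, for small $s$, with $h_0=h$ and the same Einstein constant. They depend smoothly on $s$ in the uniform $C^2$ norm. The tensor $\dot h=\partial_sh_s|_{s=0}$ equals $x^{-2}\theta$ up to an error whose $h$-norm, with two derivatives, is $O(x^\epsilon)$ for some $\epsilon>0$.

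In the geodesic chart, the boundary term of the mass tends to zero. Therefore
$$m_{VR,h}(g)=2\kappa\lim_{j\to\infty}\big(\operatorname{Vol}_g(M_j)-\operatorname{Vol}_h(X_j)\big).\tag{7.1}$$

*Proof of Theorem 1.4.* By Theorem 1.1, $g$ is Poincaré–Einstein, and its conformal infinity is that of $h$.

**Step 1:** *We may assume that $\varphi$ is the geodesic chart.*

Let $\varphi'$ be the geodesic chart, and put $\psi=\varphi\circ(\varphi')^{-1}$. The map $\psi$ is the identity on the boundary, and it makes $(X,h)$ asymptotic to itself. Hence both $\varphi'$ and $\psi$ satisfy (S).

Indicating the chart by a superscript, we have the additivity formula of [DKM23],
$$m^{\varphi}_{VR,h}(g)=m^{\varphi'}_{VR,h}(g)+m^{\psi}_{VR,h}(h).$$
Indeed, the boundary integrands on the two sides differ by quadratic, hence integrable, terms. Their boundary integrals tend to zero along a suitable exhaustion. Both summands are nonnegative by Theorem 1.1, so both vanish.

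**Step 2:** *We have $\Xi=0$.*

Let $h_s$ be given by (c) with $\theta=\Xi$. Since $\sec_h<0$, the metric $h_s$ is a background for small $s$. Put $g_s=g+\vartheta\,(h_s-h)$, where $\vartheta$ is supported in the collar and equals $1$ near infinity. Then $g_s-h_s=k$ near infinity, and
$$\|\mathrm R_{g_s}+n\kappa\|_{L^2\cap L^\infty}=O(s).$$
By Theorem 1.6, the function $S(s)=S_{h_s}(g_s)$ satisfies $S(s)\le O(s^2)$. Also $S(0)=0$.

The function $S$ is the limit of
$$S_j(s)=\int_{M_j}\big(\mathrm R_{g_s}+(n-2)\kappa\big)dV_{g_s}-\int_{X_j}\big(\mathrm R_{h_s}+(n-2)\kappa\big)dV_{h_s}-\int_{\partial X_j}\mathbb U_{h_s}(k).$$
By (2.1), the convergence is in $C^1$ with respect to $s$. Hence $S'(0)=0$. Since $g$ and $h$ are Einstein, the variations of the two bulk integrals are boundary terms, and
$$S_j'(0)=\int_{\partial X_j}\Big(\mathbb U_g(\dot h)-\mathbb U_h(\dot h)-\partial_s\big|_{s=0}\mathbb U_{h_s}(k)\Big).$$

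Take level sets of $x$ for the $\partial X_j$. Up to terms quadratic in $k$, the integrand is bilinear in $k$ and $\dot h$. Since $|k|=O(x^{n-1})$, only the leading terms of $k$ and $\dot h$ contribute in the limit.

For a metric $x^{-2}(dx^2+\gamma_x)$ and a tangential tensor $x^{-2}\lambda_x$, the boundary form is
$$\mathbb U=\Big(x\partial_x\operatorname{tr}_{\gamma_x}\lambda_x-\operatorname{tr}_{\gamma_x}\lambda_x+\tfrac12\langle x\partial_x\gamma_x,\lambda_x\rangle\Big)x^{1-n}dA_{\gamma_x}.$$
In the difference above, the contributions of the first two terms cancel. The third term gives
$$0=S'(0)=\frac{n-1}2\int_{\partial X}|\Xi|^2dA_\gamma .$$
By (b), $g$ and $h$ are isometric near infinity.

**Step 3:** *If $\pi_1(\overline X,\partial X)=0$, the isometry extends.*

Let $\iota$ be the isometry from a closed collar $X_\infty\subset X$ onto a collar $M_\infty\subset M$. By assumption, the preimage of $X_\infty$ in $Y$ is connected. Einstein metrics are real analytic, so $\iota$ continues to a local isometry $Y\to M$ [KN63, Chapter VI]. This map is $\Gamma$-invariant over $X_\infty$, and hence everywhere. It thus descends to a Riemannian covering $X\to M$ that extends $\iota$.

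A second component of the preimage of $M_\infty$ would be a closed noncompact subset of the relatively compact set $X\setminus X_\infty$. This is impossible, so the covering has one sheet. ∎

*Proof of Corollary 1.5.* Let $h$ and $g$ be the two metrics. The geodesic chart is the identity on the boundary, so it extends to a map homotopic to the identity. The universal cover of $X$ is contractible, hence spin. Thus (S) holds in both directions.

By Theorem 1.1, both $m_{VR,h}(g)$ and $m_{VR,g}(h)$ are nonnegative. By (7.1), their sum is zero. So both vanish, and Steps 2 and 3 above show that $g$ and $h$ are isometric. ∎

## References

[BCG95] G. Besson, G. Courtois, S. Gallot, *Entropies et rigidités des espaces localement symétriques de courbure strictement négative*, Geom. Funct. Anal. 5 (1995).

[Biq00] O. Biquard, *Métriques d'Einstein asymptotiquement symétriques*, Astérisque 265 (2000).

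[Biq08] O. Biquard, *Continuation unique à partir de l'infini conforme pour les métriques d'Einstein*, Math. Res. Lett. 15 (2008).

[BC14] S. Brendle, O. Chodosh, *A volume comparison theorem for asymptotically hyperbolic manifolds*, Comm. Math. Phys. 332 (2014).

[CGJQ24] S.-Y. A. Chang, Y. Ge, X. Jin, J. Qing, *Perturbation compactness and uniqueness for a class of conformally compact Einstein manifolds*, Adv. Nonlinear Stud. 24 (2024).

[CSY25] J. Chen, Y. Shan, Y. Ye, *The volume comparison of symmetric spaces of non-compact type of rank 1*, arXiv:2508.08674.

[CDLS05] P. T. Chruściel, E. Delay, J. M. Lee, D. N. Skinner, *Boundary regularity of conformally compact Einstein metrics*, J. Differential Geom. 69 (2005).

[CH03] P. T. Chruściel, M. Herzlich, *The mass of asymptotically hyperbolic Riemannian manifolds*, Pacific J. Math. 212 (2003).

[DKM23] M. Dahl, K. Kröncke, S. McCormick, *A volume-renormalized mass for asymptotically hyperbolic manifolds*, arXiv:2307.06196.

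[FG12] C. Fefferman, C. R. Graham, *The ambient metric*, Ann. of Math. Stud. 178 (2012).

[GL91] C. R. Graham, J. M. Lee, *Einstein metrics with prescribed conformal infinity on the ball*, Adv. Math. 87 (1991).

[GrL83] M. Gromov, H. B. Lawson, *Positive scalar curvature and the Dirac operator on complete Riemannian manifolds*, Publ. Math. IHÉS 58 (1983).

[HP83] S. W. Hawking, D. N. Page, *Thermodynamics of black holes in anti-de Sitter space*, Comm. Math. Phys. 87 (1983).

[HJS16] X. Hu, D. Ji, Y. Shi, *Volume comparison of conformally compact manifolds with scalar curvature $R\ge-n(n-1)$*, Ann. Henri Poincaré 17 (2016).

[Kas88] G. Kasparov, *Equivariant KK-theory and the Novikov conjecture*, Invent. Math. 91 (1988).

[KN63] S. Kobayashi, K. Nomizu, *Foundations of differential geometry*, Vol. I, Interscience, 1963.

[KOP25] K. Kröncke, F. Oronzio, A. Pinoy, *Green functions and a positive mass theorem for asymptotically hyperbolic 3-manifolds*, arXiv preprint, 2025.

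[Lee06] J. M. Lee, *Fredholm operators and Einstein metrics on conformally compact manifolds*, Mem. Amer. Math. Soc. 183 (2006).

[Léo14] C. Léonard, *A survey of the Schrödinger problem and some of its connections with optimal transport*, Discrete Contin. Dyn. Syst. 34 (2014).

[Lla98] M. Llarull, *Sharp estimates and the Dirac operator*, Math. Ann. 310 (1998).

[McC26] S. McCormick, *Scalar curvature, volume comparison and renormalised volume*, arXiv:2612.12750.

[Qin03] J. Qing, *On the rigidity for conformally compact Einstein manifolds*, Int. Math. Res. Not. (2003).

[SY79] R. Schoen, S.-T. Yau, *On the proof of the positive mass conjecture in general relativity*, Comm. Math. Phys. 65 (1979).

[Wan01] X. Wang, *The mass of asymptotically hyperbolic manifolds*, J. Differential Geom. 57 (2001).

[Wit81] E. Witten, *A new proof of the positive energy theorem*, Comm. Math. Phys. 80 (1981).

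[Wit82] E. Witten, *Supersymmetry and Morse theory*, J. Differential Geom. 17 (1982).

[Zha01] W. Zhang, *Lectures on Chern–Weil theory and Witten deformations*, World Scientific, 2001.
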